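\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ade}{\mathbb A}
\newcommand{\GG}{\mathbf G}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sa}{\mathsf a}
\newcommand{\st}{\mathsf t}
\newcommand{\sz}{\mathsf z}
\newcommand{\vep}{\varepsilon}

\title{Non-escape of mass for Hecke eigenfunctions on symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

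\begin{document}

\begin{abstract}
We bound the mass that a Hecke eigenfunction can place in the cusps of a congruence quotient of a symplectic group. For every $\QQ$-simple group of type $C_r$, $r\ge1$, we find $s>0$ such that
$$\int\alpha^s|\phi|^2\,d\mu\ll\int|\phi|^2\,d\mu$$
uniformly over all bounded Hecke eigenfunctions $\phi$, where $\alpha$ is the Margulis height function. It follows that every arithmetic quantum limit is a probability measure on Siegel modular varieties of any genus, on Hilbert--Siegel varieties, and on congruence quaternionic hyperbolic manifolds. No bound towards the Ramanujan conjecture is used. The modular surface was treated by Soundararajan, and a quotient of hyperbolic $4$-space by de Faveri and Shem-Tov.
\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification 2020:} \texttt{11F46, 11F60, 58J51}.

\setcounter{tocdepth}{1}
\tableofcontents

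\section{Introduction}

The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that the measures $|\phi|^2d\mu$ attached to Laplace eigenfunctions on a negatively curved manifold equidistribute as the eigenvalue grows. Lindenstrauss \cite{Li} proved it for Hecke eigenfunctions on compact congruence surfaces. On the modular surface he showed that every limit is a multiple $c\mu$ of the uniform measure, with $0\le c\le1$. The possibility $c<1$ is called \emph{escape of mass}. Measure rigidity does not rule it out.

Soundararajan \cite{So} proved that $c=1$, using the multiplicativity of Fourier coefficients, and Zaman \cite{Za} extended the argument to Hilbert modular varieties. De Faveri and Shem-Tov \cite{FS1} excluded escape of mass on a congruence quotient of hyperbolic $4$-space, where the coefficients are no longer multiplicative; see \cite{FS2} for an application. Without Hecke operators, Cohen, Li and Tao \cite{CLT} have shown that on a hyperbolic surface of finite area not all of the mass can escape. These results all concern spaces of $\QQ$-rank one or surfaces with cusps.

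In higher rank, Silberman and Venkatesh \cite{SV1} constructed lifts of non-degenerate limit measures that are invariant under a maximal split torus. They used them in \cite{SV2} to prove equidistribution on certain compact quotients. On a non-compact quotient their construction gives a measure of mass at most one, which might be zero. For Siegel modular forms, J\"a\"asaari, Lester and Saha \cite{JLS} proved equidistribution of Saito--Kurokawa lifts in genus two, assuming the generalized Riemann hypothesis.

\subsection{Groups of symplectic type}
Let $\GG$ be a simply connected, almost $\QQ$-simple group of absolute type $C_r$, where $C_1=A_1$ and $C_2=B_2$. The groups in \cite{So,Za,FS1} are of type $C_1$ or $C_2$. Further examples are $\Sp_{2r}$ over any number field, and the groups that define arithmetic lattices in $\Sp(a,b)$.

By the classification of these groups \cite[\S2.3]{PR}, there is a number field $\Bbbk$ such that $\GG$ is the restriction of scalars of the isometry group of a non-degenerate form on a right vector space $V$ over a division algebra $D$. There are two possibilities:
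\begin{enumerate}
\item[(A)] $D=\Bbbk$ and the form is alternating;
\item[(B)] $D$ is a quaternion algebra over $\Bbbk$ and the form is Hermitian for the canonical involution.
\end{enumerate}
Fix an identification $V=\QQ^d$, so that $\GG\subseteq\SL_d$. Let $\mu$ be the invariant probability measure on $X=\GG(\Ade)/\GG(\QQ)$. A point $x=g\GG(\QQ)$ determines the unimodular lattice
$$\Lambda_x=g_\infty\bigl(\QQ^d\cap g_f^{-1}\widehat\ZZ^d\bigr)\subset\RR^d .$$
The Margulis height $\alpha(x)$ is the largest reciprocal covolume of a nonzero subgroup of $\Lambda_x$. It is a proper continuous function on $X$.

Let $S$ be a finite set of primes outside of which $\GG(\ZZ_p)$ is hyperspecial. A function on $X$ is a \emph{Hecke eigenfunction outside $S$} if, for each $p\notin S$, it is $\GG(\ZZ_p)$-invariant and is an eigenfunction of the spherical Hecke algebra of $\GG(\QQ_p)$.

\begin{question}\label{question}
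Let $\phi_j$ be $L^2$-normalized cusp forms on $X$ that are Hecke eigenfunctions outside $S$. Is every weak-$*$ limit of the measures $|\phi_j|^2d\mu$ a probability measure?
\end{question}

\subsection{Statement of results}
Cusp forms are bounded, so the following theorem answers Question \ref{question} with a power saving.

\begin{theorem}\label{thm:main}
There exists $s>0$, depending only on $\GG\subseteq\SL_d$, with the following property. For each $S$ there is a constant $C$ such that every bounded Hecke eigenfunction $\phi$ outside $S$ satisfies
$$\int_X\alpha^s|\phi|^2\,d\mu\le C\int_X|\phi|^2\,d\mu .$$
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\phi_j$ be as in Question \ref{question}, and suppose that $|\phi_j|^2d\mu$ converges weak-$*$ to $\mu_\infty$. Then $\mu_\infty(X)=1$. Moreover, $\int\varphi|\phi_j|^2d\mu\to\int\varphi\,d\mu_\infty$ for every continuous $\varphi$ with $|\varphi|\ll\alpha^{s'}$ for some $s'<s$.
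\end{corollary}

For instance, let $\phi$ be a normalized Hecke--Maass cusp form for $\Sp_{2r}(\ZZ)$. Its mass in the part of Siegel's fundamental domain where $\det\operatorname{Im}Z>R$ is then $O(R^{-s/2})$, with a constant depending only on $r$.

\begin{remark}
Nothing is assumed about $\phi$ at the archimedean place or at the primes in $S$. The bound is therefore uniform in the spectral parameter, degenerate or not, in the weight, and in the level at $S$. We do not identify $\mu_\infty$, and we do not treat groups of other types. We have not optimized $s$, and for $\SL_2(\ZZ)$ the exponent in \cite{So} is better.
\end{remark}

\subsection{Strategy of proof}
Theorem \ref{thm:main} is modeled on the bound of Han, Lim and Mallahi-Karai \cite[Section 4]{HLM} for moments of $\alpha$ along translated orbits. Their proof builds on Eskin--Margulis--Mozes \cite{EMM}, Benoist--Quint \cite{BQ} and Sargent \cite{Sa}. It weights sublattices of rank $i$ by means of the strictly concave function $i(n-i)$. High in the cusp, at most one primitive sublattice of each rank then comes close to realizing the height, and it suffices to prove an inequality for a single sublattice.

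We use this idea to separate the overlapping cusps of $X$. It reduces the problem to the spaces $Y=\GG(\Ade)/\mathbf P(\QQ)$, where $\mathbf P$ is a maximal parabolic subgroup. In \cite{HLM} the inequality for a single sublattice is a contraction estimate. That is not available here, since the eigenvalues of $\phi$ may lie in the continuous spectrum. We prove instead that a function on $Y$ whose height is confined to a short range cannot be an approximate eigenfunction at many primes at once.

The main work is at a single prime $p$, and it must be uniform in $p$ and in the eigenvalues. A recurrence of Andrianov's type \cite{An} handles the Fourier modes that are divisible by a high power of $p$. For the other modes we split one Hecke operator into its components of degrees $-1,0,1$. These can have norm as large as a power of $p$. We show that, after a bounded term is removed, their commutators are bounded by absolute constants, and that one commutator is positive. This use of positivity is suggested by Putnam's work on hyponormal operators \cite{Pu}. The convex weight in the last step is borrowed from Carleman-type arguments such as \cite{FH}.

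\subsection{Outline of the paper}
Section \ref{sec:local} proves the estimate at one prime. Section \ref{sec:many} combines these estimates over many primes. In Section \ref{sec:alpha} we introduce the weighted height and deduce Theorem \ref{thm:main}. Section \ref{sec:counter} shows that the theorem fails for quasimodes.

\section{Local results}\label{sec:local}
Throughout this section $p$ is an odd prime, and implied constants depend only on $r$.

\subsection{Preliminaries: parabolic subgroups and twisted Hecke operators}
Let $G=\Sp_{2r}(\QQ_p)$ and $K=\Sp_{2r}(\ZZ_p)$. Fix $1\le k\le r$, put $m=r-k$, and write
$$\QQ_p^{2r}=W\oplus V_0\oplus W^*,\qquad \ZZ_p^{2r}=L_0\oplus\Lambda_0\oplus L_0^*,$$
where $W$ and $W^*$ are dual isotropic subspaces of dimension $k$ and $V_0$ is orthogonal to both. The stabilizer of $W$ is $P=MN$, with $M=\mathrm{GL}(W)\times\Sp(V_0)$. The Lie algebra of $N$ is $(W\otimes V_0)\oplus\Sym^2W$, with $\Sym^2W$ central and
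$$[w\otimes v,w'\otimes v']=\langle v,v'\rangle\,ww' .$$
For a lattice $L\subset W$ and a self-dual lattice $\Lambda\subset V_0$, define the compact groups
$$Z(L)=\exp(\Sym^2L),\qquad N(L,\Lambda)=\exp\bigl((L\otimes\Lambda)\oplus\Sym^2L\bigr).$$
Thus $N\cap K=N(L_0,\Lambda_0)$. For $b\in P$, let $\deg b$ be the valuation of $\det(b|_W)$. The modulus character of $P$ is $\delta_P(b)=p^{-(2m+k+1)\deg b}$.

Let $(\tau,\cH)$ be any unitary representation of $P$. Denote by $\cH_0$ and $\cK$ the spaces of vectors fixed by $M\cap K$ and by $P\cap K$, respectively. Averaging over $N\cap K$ defines an orthogonal projection $\Pi$, which maps $\cH_0$ onto $\cK$. For $f\in C_c(K\backslash G/K)$ and $\zeta\in\mathbb C^\times$, define an operator on $\cK$ by
\begin{equation}\label{eq:twist}
\tau_\zeta(f)=\sum_{b\in P/(P\cap K)}f(b)\,\delta_P(b)^{1/2}\zeta^{\deg b}\,\tau(b).
\end{equation}

We need only finitely many Hecke operators. Two self-dual lattices are \emph{neighbors} if their intersection has index $p$ in each. Let $T$ be $p^{-r}$ times the indicator function of the set of $g\in G$ for which $g\ZZ_p^{2r}$ is a neighbor of $\ZZ_p^{2r}$.

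Next, let $z\in M$ act by $p$ on $W$ and trivially on $V_0$. It corresponds to the cocharacter $(1,\dots,1,0,\dots,0)$ with $k$ ones, whose Weyl orbit $\mathcal O$ has $J=2^k\binom rk\ge2$ elements. By the Satake isomorphism there are $f_0,\dots,f_J\in C_c(K\backslash G/K)$ whose Satake transforms satisfy
\begin{equation}\label{eq:poly}
\sum_{i=0}^J\widehat f_i\,x^i=\prod_{\nu\in\mathcal O}(x-e^\nu).
\end{equation}
Here $f_J$ is the unit element. The inverse Satake transform is triangular for the dominance order, and its entries are fixed polynomials in $p^{\pm1/2}$ (see \cite{Gr}). Hence each member of
$$\mathcal F=\{T,f_0,\dots,f_J\}$$
is supported on matrices with entries in $p^{-J}\ZZ_p$ and has $L^1$-norm at most $p^{O(1)}$.

The main result of this section says that a unit vector cannot be close to the eigenspaces of $J+1$ different twists.

\begin{theorem}\label{thm:local}
There is $C_0=C_0(r)$ with the following property. Let $\lambda$ be a character of $C_c(K\backslash G/K)$ with $\lambda(T)\in\RR$. Let $0<\vep\le1/2$, and let $\zeta_0,\dots,\zeta_J$ satisfy
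$$1\le|\zeta_j|\le\vep^{-1},\qquad|\zeta_j-\zeta_{j'}|\ge\vep,\qquad|\zeta_j^k-\zeta_{j'}^k|\ge\vep\qquad(j\ne j').$$
Suppose that $F_0,\dots,F_J\in\cK$ satisfy $\|(\tau_{\zeta_j}(f)-\lambda(f))F_j\|\le\vep^{C_0}$ for all $j$ and all $f\in\mathcal F$. Then $\max_j\|F-F_j\|>\vep^{C_0}$ for every unit vector $F\in\cK$.
\end{theorem}

\subsection{Connection to the Hecke algebra of the Levi subgroup}
For $F\in\cH_0$, put $F_{L,\Lambda}=\tau(b)F$, where $b\in M$ takes $(L_0,\Lambda_0)$ to $(L,\Lambda)$. If $F\in\cK$, then $F_{L,\Lambda}$ is fixed by $N(L,\Lambda)$. We abbreviate $F_L=F_{L,\Lambda_0}$ and $F_\Lambda=F_{L_0,\Lambda}$. Define operators on $\cH_0$ by
$$\sa F=p^{-\frac{k-1}2}\sum_{[L:L_0]=p}F_L,\qquad
\sa^*F=p^{-\frac{k-1}2}\sum_{[L_0:L]=p}F_L,\qquad
\st F=p^{-m}\sum_\Lambda F_\Lambda,\qquad \sz=\tau(z),$$
where $\Lambda$ runs over the neighbors of $\Lambda_0$. These operators commute, since they come from the spherical Hecke algebra of $M$. The first two are adjoint to each other, $\st$ is self-adjoint, and $\sz$ is unitary. Moreover $\sa\cK\subseteq\cK$. On $\cK$ we set
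$$A=\sa|_{\cK},\qquad A^*=\Pi\sa^*,\qquad B=\Pi\st,\qquad U=\Pi\sz .$$

\begin{lemma}\label{lem:relations}
\begin{enumerate}
\item There is an operator $B'$ on $\cK$, independent of $\zeta$, such that $\|B'\|\le1$ and
$$\tau_\zeta(T)=\zeta^{-1}A+B+B'+\zeta A^*.$$
\item We have $\sum_{i=0}^J\zeta^{ki}\,U^{2J+i}\tau_\zeta(f_i)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The neighbors of $\ZZ_p^{2r}$ are the lattices
$$x(v)=\{u\in\ZZ_p^{2r}:\langle u,v\rangle\in p\ZZ_p\}+\ZZ_p\,p^{-1}v,\qquad v\in\ZZ_p^{2r}\text{ primitive}.$$
There are $p$ of them for each line $\FF_p\bar v\subset\FF_p^{2r}$. We split the sum \eqref{eq:twist} according to the position of $\bar v$ relative to $\bar L=L_0/pL_0$.

Suppose that $\bar v\in\bar L$, and choose a lift $v\in L_0$. The neighbor $x(v)$ is represented by an element of $\mathrm{GL}(W)$ taking $L_0$ to $L_0+\ZZ_pp^{-1}v$. Since $p^{-r}p^{(2m+k+1)/2}=p^{-(k-1)/2}$, these neighbors contribute $\zeta^{-1}A$. The other $p-1$ neighbors on the same line are represented by the transvections $u\mapsto u+cp^{-1}\langle v,u\rangle v$, $1\le c<p$, which lie in $N$. There are $p^k-1$ such terms in all. Their sum $B'$ has norm at most $p^{k-r}\le1$.

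Suppose that $\bar v\in\bar L^\perp\setminus\bar L$. These neighbors are the $x(v)$ for which $v\in L_0\oplus\Lambda_0$ has primitive $\Lambda_0$-component. They form one orbit of $P\cap K$. This orbit contains the lattices $L_0\oplus\Lambda\oplus L_0^*$, for $\Lambda$ a neighbor of $\Lambda_0$, and is $p^k$ times as numerous. Its contribution is $p^{k-r}\,\Pi\sum_\Lambda F_\Lambda=BF$.

Finally, the vectors $v$ with primitive $L_0^*$-component form one orbit of $P\cap K$. The corresponding neighbors include the lattices $L\oplus\Lambda_0\oplus L^*$ with $[L_0:L]=p$, and are $p^{2m+k+1}$ times as numerous. They contribute $\zeta A^*$.

(2) Since $z(N\cap K)z^{-1}\subseteq N\cap K$, we have $U^j=\Pi\sz^j$. Let $b=b_Nb_M\in NM$ lie in the support of $f_i$. The entries of $b_N$ lie in $p^{-2J}\ZZ_p$, so $z^jb_Nz^{-j}\in K$ for $j\ge2J$. For such $j$ we get $\Pi\sz^j\tau(b)=\Pi\sz^j\tau(b_M)$, and hence
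$$U^j\tau_\zeta(f_i)=\Pi\sz^j\int_Mf_i^M(l)\,\zeta^{\deg l}\tau(l)\,dl,\qquad f^M(l)=\delta_P(l)^{1/2}\int_Nf(ln)\,dn .$$
The Satake transform for $G$ is the composition of $f\mapsto f^M$ with the injective Satake transform for $M$. As $z$ is central in $M$, \eqref{eq:poly} gives $\sum_i\mathbf 1_{z^i(M\cap K)}*f_i^M=0$. Apply the representation $l\mapsto\zeta^{\deg l}\tau(l)$ to this identity, note that $\deg z=k$, and multiply on the left by $\Pi\sz^{2J}$.
\end{proof}

\subsection{Commutator estimates}
Define maps from $\cK$ to $\cH_0$ by $H=(1-\Pi)\sa^*$ and $H'=(1-\Pi)\st$.

\begin{proposition}\label{prop:hankel}
Every $F\in\cK$ satisfies
$$\tfrac12\|(1-\Pi)\sz F\|^2\le\|HF\|^2\le3\|F\|^2,\qquad\|H'F\|^2\le3\|F\|^2 .$$
\end{proposition}

\begin{proof}
For a lattice $L\subset W$, an \emph{$L$-mode} is a nontrivial character either of $Z(L)$ or of $N(L,\Lambda_0)/Z(L)=L\otimes\Lambda_0$. We call the mode \emph{central} or \emph{abelian} accordingly. The isotypic spaces of the $L$-modes are mutually orthogonal and stable under $N(L,\Lambda_0)$. Their sum is the orthogonal complement of the $N(L,\Lambda_0)$-fixed vectors.

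Say that an $L$-mode is \emph{compatible} with a sublattice $L'$ of index $p$ if it is trivial on $Z(L')$, respectively on $L'\otimes\Lambda_0$. A vector fixed by $N(L',\Lambda_0)$ has no component in an incompatible mode.

\medskip\noindent\emph{Claim 1. $\|HF\|^2\le3\|F\|^2$.}

An abelian mode is compatible with at most one $L'$. A nonzero quadratic form over $\FF_p$ vanishes on at most two hyperplanes. So by Nakayama's lemma any three of the groups $Z(L')$ generate $Z(L)$, and a central mode is compatible with at most two $L'$. Applying the Cauchy--Schwarz inequality in each $L_0$-mode gives
$$\|HF\|^2\le2p^{1-k}\,\frac{p^k-1}{p-1}\,\|F\|^2\le3\|F\|^2 .$$

\medskip\noindent\emph{Claim 2. $\|HF\|^2\ge\frac12\|(1-\Pi)\sz F\|^2$.}

Let $Q(L',L)$ be the projection onto the $L$-modes that are compatible with $L'$ and with no other sublattice of index $p$. Then
\begin{equation}\label{eq:lower}
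\|HF\|^2\ge p^{1-k}\sum_{[L_0:L']=p}\|Q(L',L_0)F_{L'}\|^2=p^{1-k}\sum_{[L:L_0]=p}\|Q(L_0,L)F\|^2 .
\end{equation}
The equality holds because the two sums have the same length and, by equivariance under $\mathrm{GL}(W)$, all of their terms are equal.

Put $L_1=p^{-1}L_0$, and let $F^\chi$ be the component of $F$ in the $L_1$-mode $\chi$. Each $F^\chi$ is fixed by $N\cap K$, and $\sum_\chi\|F^\chi\|^2=\|(1-\Pi)\sz F\|^2$. The projections $Q(L_0,L)$ preserve the $L_1$-modes. By \eqref{eq:lower} it is enough to find, whenever $F^\chi\ne0$, at least $p^{k-1}/2$ lattices $L=L_0+\ZZ_pw$, $w\in L_1\setminus L_0$, with $Q(L_0,L)F^\chi=F^\chi$.

If $\chi$ is abelian, any $w$ with $\chi(w\otimes\Lambda_0)\ne1$ will do. This excludes only a proper subspace of $L_1/L_0$, and leaves at least $p^{k-1}$ lines.

If $\chi$ is central, write $\chi(ww')=\exp(2\pi i\,\xi(w,w')/p^j)$, where $j\ge1$ and $\xi$ is an integral symmetric form on $L_1$ that is nonzero modulo $p$. Choose $w$ such that $\xi(w,w)$ is a unit. Then $\xi(u,u)$ is a unit for every $u\in L\setminus L_0$, so the restriction of $\chi$ to $Z(L)$ is a mode compatible only with $L_0$. The number of such lines is at least $(p^k-2p^{k-1})/(p-1)\ge p^{k-1}/2$.

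\medskip\noindent\emph{Claim 3. $\|H'F\|^2\le3\|F\|^2$.}

We may assume that $m\ge1$. Group the neighbors $\Lambda$ of $\Lambda_0$ according to $\Lambda^-=\Lambda\cap\Lambda_0$. The vector $(1-\Pi)F_\Lambda$ lies in the abelian $L_0$-modes that are trivial on $L_0\otimes\Lambda^-$. Different groups therefore give orthogonal vectors.

Fix $\Lambda^-$, and let $\Lambda^+$ be its dual lattice. Let $\Lambda_0,\dots,\Lambda_p$ be the self-dual lattices between them, corresponding to the lines $l_0,\dots,l_p$ of $\Lambda^+/\Lambda^-=\FF_p^2$. Put
$$N^+=\exp\bigl((L_0\otimes\Lambda^+)\oplus p^{-1}\Sym^2L_0\bigr),\qquad N^-=\exp\bigl((L_0\otimes\Lambda^-)\oplus\Sym^2L_0\bigr).$$
The finite group $N^+/N^-$ is a central extension of $\bar L\otimes\FF_p^2$ by $\Sym^2\bar L$. Let $\Pi_i$ and $\Pi_+$ be the averages over $N(L_0,\Lambda_i)$ and $N^+$. We will show that
\begin{equation}\label{eq:frame}
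\sum_{i=0}^p(\Pi_i-\Pi_+)\le2 .
\end{equation}

It suffices to check this in a nontrivial irreducible representation of $N^+/N^-$. There $\Pi_+=0$, and $\Pi_i$ is the average over $\exp(\bar L\otimes l_i)$. The group $\Sym^2\bar L$ acts by a character, given by a symmetric form on $\bar L$ of rank $\varrho$ and radical $\bar L^0$. Then $\bar L^0\otimes\FF_p^2$ also acts by a character. If the latter is nontrivial, at most one $\Pi_i$ is nonzero, and we are done.

Otherwise $\varrho\ge1$, and we are in the Schr\"odinger representation, of dimension $p^\varrho$, of the Heisenberg group of $(\bar L/\bar L^0)\otimes\FF_p^2$. Its character vanishes off the center, so $\operatorname{tr}\Pi_i=1$ and $\operatorname{tr}\Pi_i\Pi_j=p^{-\varrho}$ for $i\ne j$. If $\varrho\ge2$, the Gram matrix of unit vectors in the ranges of the $\Pi_i$ has norm at most $1+p\cdot p^{-\varrho/2}\le2$. If $\varrho=1$, then $\sum_i\Pi_i=1+\Theta$ with $\Theta=p^{-1}\sum_{y\in\FF_p^2}\tau(\exp y)$, and orthogonality of characters gives $\Theta^2=1$. This proves \eqref{eq:frame}.

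Since $\Pi_+\le\Pi$, it follows from \eqref{eq:frame} that
$$\Bigl\|(1-\Pi)\sum_{i=1}^pF_{\Lambda_i}\Bigr\|^2\le\Bigl\|\sum_{i=1}^p(\Pi_i-\Pi_+)F_{\Lambda_i}\Bigr\|^2\le2p\,\|F\|^2 .$$
Summing over the $(p^{2m}-1)/(p-1)$ choices of $\Lambda^-$ and multiplying by $p^{-2m}$ proves the claim.
\end{proof}

Because $\sa$ preserves $\cK$ and commutes with $\sa^*$ and $\st$, we have
\begin{equation}\label{eq:comm}
A^*A-AA^*=H^*H,\qquad BA-AB=H^*H' .
\end{equation}
Both commutators therefore have norm at most $3$.

\begin{corollary}\label{cor:lower}
For $u\in\cK$ and $j\ge1$ we have $\|u\|\le\|U^ju\|+5^j\|Au\|$.
\end{corollary}

\begin{proof}
Write $\sz u=v+w$ with $v=Uu$ and $w=(1-\Pi)\sz u$. By Proposition \ref{prop:hankel} and \eqref{eq:comm},
\begin{equation}\label{eq:step}
\|u\|^2-\|Uu\|^2=\|w\|^2\le2\|Hu\|^2\le2\|Au\|^2 .
\end{equation}
We next bound $\|Av\|$. Note that $\|\sa^*\sz u\|=\|Au\|$ and $\Pi\sa^*w=0$, so $\|A^*v\|\le\|Au\|$. Also $(1-\Pi)\sa Hv=(1-\Pi)\sa\sa^*v=HAv$. Hence
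$$\|Hv\|^2=\langle\sa^*\sz u,Hv\rangle-\langle w,HAv\rangle\le\|Au\|\,\|Hv\|+\sqrt6\,\|Au\|\,\|Av\| .$$
Since $\|Av\|^2=\|A^*v\|^2+\|Hv\|^2$, we obtain $\|Av\|^2\le(2+\sqrt6)\|Au\|\|Av\|$. Thus $\|AUu\|\le5\|Au\|$. Now add up \eqref{eq:step} for the vectors $u,Uu,\dots,U^{j-1}u$.
\end{proof}

\subsection{Regularization and proof of the local estimate}
As $A$ and $B$ may be large, a small change in a vector can change its images a great deal. The next lemma deals with this, using only the bound on the commutators.

\begin{lemma}\label{lem:reg}
Let $Y_1,Y_2,Y_3$ be bounded self-adjoint operators on a Hilbert space with $\|[Y_i,Y_j]\|\le3$. Put $\|v\|_1=\|v\|+\sum_i\|Y_iv\|$. Let $0<\kappa\le1$, and let $F$ be a unit vector such that, for all $v$,
$$|\langle Y_iF,v\rangle|\le\kappa^4\|v\|_1\quad(i=1,2),\qquad|\langle Y_3F,v\rangle|\le\kappa^4\|v\|_1+\|v\| .$$
Then some vector $u$ satisfies $\|F-u\|\ll\kappa^{1/2}$ and $\|Y_1u\|+\|Y_2u\|\ll\kappa$, with absolute constants.
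\end{lemma}

\begin{proof}
For any $u$ we have $\langle Y_i^2u,Y_j^2u\rangle=\langle Y_jY_iu,Y_iY_ju\rangle+\langle[Y_j,Y_i]Y_iu,Y_ju\rangle$. Polarizing the first term gives
\begin{equation}\label{eq:elliptic}
\operatorname{Re}\langle Y_i^2u,Y_j^2u\rangle\ge\tfrac12\|Y_iY_ju\|^2-5\|u\|^2-3\|Y_iu\|\,\|Y_ju\| .
\end{equation}
Let $\Delta=\sum_iY_i^2$ and $u=(1+\kappa^2\Delta)^{-1}F$. Then $\|u\|\le1$, $\|Y_iu\|\le\kappa^{-1}$ and $\|\Delta u\|\le\kappa^{-2}$. Summing \eqref{eq:elliptic} over $i$ and $j$ shows that $\|Y_iu\|_1\ll\kappa^{-2}$. As $F-u=\kappa^2\Delta u$, the hypotheses with $v=Y_iu$ yield
$$\|F-u\|^2\le\langle F,F-u\rangle=\kappa^2\sum_i\langle Y_iF,Y_iu\rangle\ll\kappa .$$
For $i=1,2$, the hypotheses and \eqref{eq:elliptic} give
$$\|Y_iu\|^2=\operatorname{Re}\langle Y_iF,Y_iu\rangle-\kappa^2\sum_j\operatorname{Re}\langle Y_j^2u,Y_i^2u\rangle\ll\kappa^2+\kappa\|Y_iu\| ,$$
and so $\|Y_iu\|\ll\kappa$.
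\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $\delta=\vep^{C_0}$, and suppose that a unit vector $F$ satisfies $\|F-F_j\|\le\delta$ for all $j$. Since $\|U\|\le1$, Lemma \ref{lem:relations}(2) gives
$$\Bigl\|\sum_{i=0}^J\lambda(f_i)\,\zeta_j^{ki}\,U^{2J+i}F_j\Bigr\|\le\vep^{-O(1)}\delta\qquad(0\le j\le J).$$
Divide by $\max_i|\lambda(f_i)|$, which is at least $\lambda(f_J)=1$. The coefficients are now at most $\vep^{-O(1)}$, so we may replace $F_j$ by $F$. The inverse of the Vandermonde matrix $(\zeta_j^{ki})$ has entries at most $\vep^{-O(1)}$. Taking the index $i$ at which $|\lambda(f_i)|$ is largest, we conclude that
\begin{equation}\label{eq:U}
\|U^{3J}F\|\le\|U^{2J+i}F\|\le\vep^{-O(1)}\delta .
\end{equation}

Let $Y_1$ and $Y_2$ be the real and imaginary parts of $A$, and let $Y_3=B-\lambda(T)$. By \eqref{eq:comm}, their commutators have norm at most $3$. For $R_j=\tau_{\zeta_j}(T)-\lambda(T)$ and $v\in\cK$, Lemma \ref{lem:relations}(1) gives
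$$|\langle R_jF,v\rangle|\le\|R_jF_j\|\,\|v\|+\|F-F_j\|\,\|R_j^*v\|\le\vep^{-O(1)}\delta\,\|v\|_1 .$$
Using $j=0,1,2$ to separate the powers of $\zeta$, we get a bound of the same form for each of $\langle AF,v\rangle$, $\langle A^*F,v\rangle$ and $\langle(Y_3+B')F,v\rangle$.

Choose $C_1=C_1(r)$ so that the factors $\vep^{-O(1)}\delta$ in these three bounds and in \eqref{eq:U} are at most $\kappa^4:=\vep^{C_0-C_1}$, and take $C_0>C_1$. Lemma \ref{lem:reg} provides $u\in\cK$ with $\|F-u\|\ll\kappa^{1/2}$ and $\|Au\|\ll\kappa$. By Corollary \ref{cor:lower},
$$1\le\|U^{3J}F\|+2\|F-u\|+5^{3J}\|Au\|\ll\kappa^{1/2}.$$
As $\vep\le1/2$, this is false once $C_0$ is large enough.
\end{proof}

\section{Passage from one prime to many primes}\label{sec:many}
We return to the global setting and apply Theorem \ref{thm:local} in one cusp. From now on, implied constants may depend on $\GG\subseteq\SL_d$.

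For a $D$-subspace $\mathbf W\subseteq V$, let $w$ be the exterior product of a $\QQ$-basis of $\mathbf W$, and set
$$\eta(g,\mathbf W)=-\sum_{v\le\infty}\log\|g_vw\|_v\qquad(g\in\GG(\Ade)).$$
Here the norm is Euclidean at $\infty$ and is the maximum norm at the primes. Thus $e^{-\eta(g,\mathbf W)}$ is the covolume of $\Lambda_x\cap g_\infty\mathbf W_\RR$, where $x=g\GG(\QQ)$, and $\eta(g,0)=\eta(g,V)=0$.

Fix a nonzero totally isotropic $\mathbf W$ with stabilizer $\mathbf P$. By the product formula, $\eta=\eta(\cdot,\mathbf W)$ is a function on $Y=\GG(\Ade)/\mathbf P(\QQ)$. We give $Y$ the measure that agrees locally with $\mu$.

Let $\mathcal P_R$ be the set of primes in $[R,2R]$ that split completely in $\Bbbk$. For large $R$, Chebotarev's theorem gives $|\mathcal P_R|\gg R/\log R$. For such $R$ and $p\in\mathcal P_R$, the pair $(\GG(\QQ_p),\GG(\ZZ_p))$ is a product of copies of $(\Sp_{2r}(\QQ_p),\Sp_{2r}(\ZZ_p))$. The module $\ZZ_p^d$ is the sum of $\iota$ copies of the standard module of each factor, where $\iota=1$ in case (A) and $\iota=2$ in case (B).

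We choose one factor $(G_p,K_p)$ and write $\GG(\Ade)=G_p\times G^p$. In this factor, $\mathbf P$ becomes the stabilizer $P_p$ of an isotropic subspace of dimension $k=\iota\dim_D\mathbf W$. Let $\mathcal F_p$ be the corresponding set of Hecke operators from Section \ref{sec:local}. They act by $(fu)(y)=\int_{G_p}f(b)u(b^{-1}y)\,db$.

\begin{proposition}\label{prop:many}
Let $\sigma_0=1/(9C_0)$, let $0\le\sigma\le\sigma_0$, and let $R$ be sufficiently large in terms of $\GG\subseteq\SL_d$. For each $p\in\mathcal P_R$, let $\lambda_p$ be a character of $C_c(K_p\backslash G_p/K_p)$ with $\lambda_p(T)\in\RR$. Suppose that $u\in L^2(Y)$ is fixed by all these $K_p$ and is supported where $|\eta|\le(\log R)^2$. Then
$$\|e^{\sigma\eta}u\|\le R^2\max_{p\in\mathcal P_R}\ \max_{f\in\mathcal F_p}\bigl\|e^{\sigma\eta}(f-\lambda_p(f))u\bigr\| .$$
\end{proposition}

\begin{proof}
Let $\mathcal L\subset L^2(Y)$ be the space of vectors fixed by all $K_p$, $p\in\mathcal P_R$. For $\omega\in\mathbb C$ and $f\in\mathcal F_p$, put $f_\omega=e^{\omega\eta}fe^{-\omega\eta}$. This is a bounded operator on $\mathcal L$. On $\GG(\Ade)$ the function $\eta$ is a sum of local terms, so $f_\omega$ and its adjoint act only on the variable at $p$. Hence these operators commute for different primes.

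We first identify $f_\omega$ with an operator of Section \ref{sec:local}. Give $Y'=(P_p\times G^p)/\mathbf P(\QQ)$ the measure induced by a right Haar measure. Then
$$(\tau(b)F)(y)=\delta_{P_p}(b)^{-1/2}F(b^{-1}y)$$
defines a unitary representation of $P_p$ on $L^2(Y')$. As $G_p=K_pP_p$, restriction to $Y'$ embeds $\mathcal L$ isometrically into the space $\cK$ of this representation. On $Y'$ we have $\eta(by)=\eta(y)+\iota\deg b\cdot\log p$. So $f_\omega$ is the restriction of $\tau_\zeta(f)$, with $\zeta=p^{\iota\omega}$.

Set
$$\vartheta=(\log R)^{-3},\qquad\omega_j=\sigma+\mathrm ij\vartheta\quad(0\le j\le J),\qquad\vep=R^{-3\sigma_0},\qquad\delta=\vep^{C_0}=R^{-1/3}.$$
The numbers $\zeta_j=p^{\iota\omega_j}$ have modulus between $1$ and $(2R)^{2\sigma_0}$. They and their $k$th powers are separated by $\gg(\log R)^{-2}$. Thus they satisfy the hypotheses of Theorem \ref{thm:local}. Let $E_{p,j}$ be the spectral projection, for the interval $[0,\delta^2]$, of the operator
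$$\sum_{f\in\mathcal F_p}(f_{\omega_j}-\lambda_p(f))^*(f_{\omega_j}-\lambda_p(f))$$
on $\mathcal L$. Theorem \ref{thm:local} shows that $\max_j\|v-E_{p,j}v\|>\delta$ for every unit vector $v\in\mathcal L$.

For such a vector put $v_0=v$ and $v_{j+1}=E_{p,j}v_j$. Then $\|v-E_{p,j}v\|\le\|v-v_{j+1}\|$, and so
$$1-\|v_{J+1}\|^2=\sum_{j=0}^J\|v_j-v_{j+1}\|^2\ge\frac{\delta^2}{J+1}.$$
Define the projections $E_j=\prod_{p\in\mathcal P_R}E_{p,j}$. Regrouping the factors by primes, we find that, as $R\to\infty$,
\begin{equation}\label{eq:product}
\|E_J\cdots E_0\|^2\le\prod_{p\in\mathcal P_R}\|E_{p,J}\cdots E_{p,0}\|^2\le\exp\Bigl(-\frac{\delta^2|\mathcal P_R|}{J+1}\Bigr)=o(1).
\end{equation}

Suppose now that the proposition fails for $u$. Normalize $F=e^{\sigma\eta}u$ to be a unit vector. Then $\|F-E_{p,0}F\|\ll R^{-2}/\delta$ for each $p$, and therefore $\|F-E_0F\|=o(1)$. We have $E_j=e^{\mathrm ij\vartheta\eta}E_0e^{-\mathrm ij\vartheta\eta}$, and $|\vartheta\eta|\le1/\log R$ on the support of $F$. Hence $\|F-E_jF\|=o(1)$ for every $j$, and $\|F-E_J\cdots E_0F\|=o(1)$. This contradicts \eqref{eq:product}.
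\end{proof}

\section{Upper bounds for moments of the $\alpha$-function}\label{sec:alpha}
We now prove Theorem \ref{thm:main}. We may assume that $V$ has a nonzero totally isotropic subspace, since otherwise $X$ is compact.

\subsection{Reduction to a weighted height}
Let $n=\dim_DV$ and $q_i=i(n-i)$. For $x=g\GG(\QQ)$, define
$$h(x)=\max\Bigl\{0,\ \max_{\mathbf W}\frac{\eta(g,\mathbf W)}{q_{\dim_D\mathbf W}}\Bigr\},$$
where $\mathbf W$ runs over the nonzero totally isotropic $D$-subspaces. The maximum is attained, because a lattice has only finitely many subgroups of bounded covolume. The function $h$ plays the part of the Benoist--Quint function in \cite{HLM}.

\begin{lemma}\label{lem:height}
There is a constant $c_0$ such that the following hold for every $x=g\GG(\QQ)$.
\begin{enumerate}
\item Every $D$-subspace $\mathbf W$ of dimension $i$ satisfies $\eta(g,\mathbf W)\le q_ih(x)+c_0$.
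\item At most one $D$-subspace $\mathbf W$ of dimension $i$ satisfies $\eta(g,\mathbf W)>(q_i-1)h(x)+c_0$.
\item $h(x)\le\log\alpha(x)\le c_0(1+h(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $g$ from the notation. The covolume inequality \cite[Lemma 5.6]{EMM} states that
\begin{equation}\label{eq:submodular}
\eta(\mathbf W)+\eta(\mathbf W')\le\eta(\mathbf W\cap\mathbf W')+\eta(\mathbf W+\mathbf W').
\end{equation}
The trace of the form on $V$ is a non-degenerate $\GG$-invariant $\QQ$-bilinear form. It gives $\GG$-equivariant rational isomorphisms $\bigwedge^j\QQ^d\to\bigwedge^{d-j}\QQ^d$ that take the line of $\mathbf W$ to the line of $\mathbf W^\perp$. Hence $\eta(\mathbf W^\perp)=\eta(\mathbf W)+O(1)$.

The subspace $\mathbf W_0=\mathbf W\cap\mathbf W^\perp$ is totally isotropic, of dimension at most $\min(i,n-i)$, and $\mathbf W+\mathbf W^\perp=\mathbf W_0^\perp$. So \eqref{eq:submodular} gives $\eta(\mathbf W)\le\eta(\mathbf W_0)+O(1)\le q_ih(x)+O(1)$, which is (1).

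If $\mathbf W\ne\mathbf W'$ have dimension $i$, their intersection has dimension $i-j$ for some $j\ge1$. By \eqref{eq:submodular} and (1),
$$\eta(\mathbf W)+\eta(\mathbf W')\le(q_{i-j}+q_{i+j})h(x)+2c_0=2(q_i-j^2)h(x)+2c_0 .$$
This proves (2).

The first inequality in (3) is clear. For the second, let $g_\infty v$ be a shortest nonzero vector of $\Lambda_x$, of length $\ell$. Minkowski's theorem gives $\ell\ll1$ and $\alpha(x)\ll\ell^{-d}$. The order of $D$ that preserves $\ZZ^d$ commutes with $\GG$, so it preserves $\Lambda_x$. Hence $e^{-\eta(vD)}\ll\ell^{[D:\QQ]}\ll\ell$. Now apply (1) to $vD$, and enlarge $c_0$.
\end{proof}

\subsection{The weighted mass and its maximum}
Integration over Siegel sets, as in \cite[Lemma 3.10]{EMM}, shows that some positive power of $\alpha$ is integrable on $X$. Fix $0<\sigma_1\le\sigma_0$ such that $e^{2\sigma_1h}$ is integrable, and consider the convex function
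$$\psi(t)=\sigma_1t-t^{5/6}\qquad(t\ge0).$$

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize $\|\phi\|_2=1$. For integers $t\ge0$, let $\mathsf m(t)$ be the $L^2$-norm of $\phi$ on $\{t\le h<t+1\}$. Since $\phi$ is bounded, $\mathsf m(t)e^{\psi(t)}$ tends to zero, and so it attains its maximum at some $t_0$. We will bound $t_0$ independently of $\phi$. Assume that $t_0$ is large.

Put $\beta=\psi'(t_0)\in[\sigma_1/2,\sigma_1]$ and $\mathsf M=\mathsf m(t_0)e^{\beta t_0}>0$. The quantity
$$\psi(t)-\psi(t_0)-\beta(t-t_0)=t_0^{5/6}\Bigl(1+\tfrac56\bigl(\tfrac t{t_0}-1\bigr)-\bigl(\tfrac t{t_0}\bigr)^{5/6}\Bigr)$$
is nonnegative, and is at least $c\,t_0^{5/6}$ when $|t-t_0|\ge t_0/5$, for an absolute $c>0$. By the choice of $t_0$,
\begin{equation}\label{eq:bump}
\mathsf m(t)e^{\beta t}\le\mathsf M\ \text{ for all }t,\qquad\mathsf m(t)e^{\beta t}\le\mathsf Me^{-ct_0^{5/6}}\ \text{ if }|t-t_0|\ge t_0/5 .
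\end{equation}

Choose $i$ such that the points of $\{t_0\le h<t_0+1\}$ at which $h$ is attained in dimension $i$ carry mass at least $\mathsf m(t_0)^2/n$. Let $Y$ and $\eta$ be attached to a totally isotropic subspace of dimension $i$. By Witt's theorem, the fibers of $Y\to X$ are indexed by all such subspaces. Pull $h$ and $\phi$ back to $Y$, and put $\rho=q_ih-\eta\ge0$. Define
\begin{align*}
\Omega^-&=\{|h-t_0|\le t_0/4,\ \rho\le t_0/16\},\\
\Omega&=\{|h-t_0|\le t_0/2,\ \rho\le t_0/8\},\\
\Omega^+&=\{|h-t_0|\le2t_0/3,\ \rho\le t_0/4\}.
\end{align*}
On $\Omega^+$ we have $\rho<h-c_0$. By Lemma \ref{lem:height}(2), the map $Y\to X$ is injective on $\Omega^+$.

Let $u=\mathbf 1_\Omega\phi$, $\sigma=\beta/q_i$ and $R=\exp(t_0^{2/3})$. For large $t_0$, the set $\mathcal P_R$ is disjoint from $S$, and $|\eta|\le2q_it_0\le(\log R)^2$ on $\Omega$. Let $\lambda_p$ be the eigencharacter of $\phi$ at $G_p$. The number $\lambda_p(T)$ is real because $T$ is self-adjoint on $L^2(X)$. The functions $h$ and $\eta$ are $K_p$-invariant, so Proposition \ref{prop:many} applies to $u$. Since $e^{\sigma\eta}=e^{\beta h}e^{-\sigma\rho}$, the choice of $i$ gives
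\begin{equation}\label{eq:main}
\|e^{\sigma\eta}u\|\ge\mathsf M/\sqrt n .
\end{equation}

For $p\in\mathcal P_R$ and $f\in\mathcal F_p$, the eigenvalue equation for $\phi$ gives
$$\bigl((f-\lambda_p(f))u\bigr)(y)=\int_{G_p}f(b)\bigl(\mathbf 1_\Omega(b^{-1}y)-\mathbf 1_\Omega(y)\bigr)\phi(b^{-1}y)\,db .$$
An element of the support of $f$ changes $\eta$, $h$ and $\rho$ by $O(\log R)=O(t_0^{2/3})$. The integrand therefore vanishes unless $b^{-1}y\in\Omega^+\setminus\Omega^-$. On that set, either $|h-t_0|>t_0/4$ or $\rho>t_0/16$. Using $\|f\|_{L^1}\le R^{O(1)}$, the injectivity on $\Omega^+$, and \eqref{eq:bump}, we obtain
\begin{equation}\label{eq:error}
\begin{split}
\bigl\|e^{\sigma\eta}(f-\lambda_p(f))u\bigr\|&\le R^{O(1)}\bigl\|e^{\beta h-\sigma\rho}\,\phi\,\mathbf 1_{\Omega^+\setminus\Omega^-}\bigr\|\\
&\le R^{O(1)}\,t_0\,\mathsf M\bigl(e^{-ct_0^{5/6}}+e^{-\sigma t_0/16}\bigr).
\end{split}
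\end{equation}
Proposition \ref{prop:many}, together with \eqref{eq:main} and \eqref{eq:error}, now yields
$$1\le\exp\bigl(O(t_0^{2/3})-c\,t_0^{5/6}\bigr).$$
Thus $t_0$ is bounded in terms of $\GG\subseteq\SL_d$ and $S$.

As $\mathsf m(t_0)\le1$, it follows that $\mathsf m(t)\ll_Se^{-\psi(t)}$ for every $t$. Therefore
$$\int_Xe^{\sigma_1h}|\phi|^2\,d\mu\ll_S\sum_{t\ge0}e^{-\sigma_1t+2t^{5/6}}<\infty .$$
By Lemma \ref{lem:height}(3), the theorem holds with $s=\sigma_1/c_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}, the integral of $|\varphi||\phi_j|^2$ over $\{\alpha>R\}$ is $O(R^{s'-s})$, uniformly in $j$. The same bound holds for $\mu_\infty$, because $\int\alpha^sd\mu_\infty\le C$. Since $\{\alpha\le R\}$ is compact, the convergence follows. Taking $\varphi=1$ gives $\mu_\infty(X)=1$.
\end{proof}

\section{Counter-examples}\label{sec:counter}
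A familiar example shows that Theorem \ref{thm:main} does not extend to approximate eigenfunctions, even on the modular surface.

Fix a nonzero real function $\chi\in C_c^\infty(1,2)$. For $L\ge1$, put $\Phi(y)=y^{1/2}\chi(L^{-1}\log y)$ and
$$\phi_L(z)=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\ZZ)}\Phi(\operatorname{Im}\gamma z).$$
In the standard fundamental domain, $\phi_L$ is supported in $\{y>e^L\}$. All of its mass therefore escapes as $L\to\infty$.

The Laplacian $\Delta$ replaces $\Phi$ by $y^2\Phi''$. The normalized classical Hecke operator $T_p$ replaces it by $p^{-1/2}\Phi(py)+p^{1/2}\Phi(y/p)$. For every prime $p\le e^L$ we thus have
$$\|(\Delta+\tfrac14)\phi_L\|\ll L^{-2}\|\phi_L\|,\qquad\|(T_p-2)\phi_L\|\ll(\log p)^2L^{-2}\|\phi_L\| .$$
So the $\phi_L$ are joint quasimodes of the Laplacian and of each fixed Hecke operator. Escape of mass therefore cannot be excluded by using only the Hecke relations that survive in the limit. This is why the primes in Section \ref{sec:alpha} grow with the height.

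\end{document}
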